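\documentclass[fleqn,11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm*}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{lem*}{Lemma}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\uB}{\mathrm{uB}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\lb}{\mathrm{lb}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\PFA}{\mathsf{PFA}}
\newcommand{\Sealing}{\mathsf{Sealing}}
\newcommand{\restrict}{\mathord{\restriction}}
\newcommand{\less}{\mathord{<}}
\DeclareMathOperator{\Ult}{Ult}
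\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\p}{p}

\begin{document}

\title{Sealing from the Proper Forcing Axiom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that the Proper Forcing Axiom holds, that there is a proper class of Woodin cardinals, and that $\lambda$ is a limit of strong cardinals. We show that Woodin's principle $\Sealing$ holds in every generic extension in which $\lambda$ is countable. No supercompact cardinal or iterability hypothesis is assumed. Guessing models supply a forcing predicate, which the semiscale argument of Larson, Sargsyan and Wilson \cite{LSW} converts into absolutely complementing trees. The wellfoundedness of the Wadge order takes the place of iterability.
\end{abstract}

\maketitle

\section{Introduction}

Woodin showed that if there is a proper class of Woodin cardinals and $A$ is a universally Baire set of reals, then set forcing cannot change the theory of $L(A,\R)$. His principle $\Sealing$ asks the same of the model built over the whole collection $\Gamma^\infty$ of universally Baire sets. As formulated in \cite{STexact}, it is the conjunction of two statements.
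\begin{itemize}
\item In every set-generic extension, $L(\Gamma^\infty,\R)$ satisfies $\AD^+$, and its sets of reals are exactly the members of $\Gamma^\infty$.
\item For successive set-generic extensions $V[g]\subseteq V[g][h]$, there is an elementary embedding of $L(\Gamma^\infty,\R)^{V[g]}$ into $L(\Gamma^\infty,\R)^{V[g][h]}$ sending each universally Baire set to its canonical expansion.
\end{itemize}

Given a proper class of Woodin cardinals, Woodin obtained $\Sealing$ by collapsing $2^{2^\kappa}$ for a supercompact cardinal $\kappa$ (see Section 3.4 of \cite{Larson}). Sargsyan and Trang obtained it from a strong cardinal and an iterability hypothesis on the universe \cite{STiter}. They also computed its consistency strength over a mild base theory, and argued that it marks the limit of the core model induction in its present form \cite{STexact}. That method is the source of the best known lower bounds for the Proper Forcing Axiom ($\PFA$). It yields a model of the Largest Suslin Axiom \cite{LSA}, which falls short of $\Sealing$. This leaves the problem of whether $\Sealing$ can be reached from $\PFA$ without assuming large cardinals that give it on their own. We show that it can. In particular, our main theorem (stated in Section \ref{sec-main}) gives the following.

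\begin{thm}\label{thm-con}
The consistency of $\ZFC+\PFA+{}$``there are a proper class of Woodin cardinals and infinitely many strong cardinals'' implies that of $\ZFC+\Sealing+{}$``there is a proper class of Woodin cardinals.''
\end{thm}

The starting point is an idea of Larson, Sargsyan and Wilson \cite[Theorem 4.2]{LSW}. Suppose that a model has a predicate $F$ telling it how a semiscale expands to its collapse extensions. The tree of the expanded semiscale is then independent of the generic filter, so it lies in the model itself. In \cite{LSW} the predicate is added to the model by hand. We show that under $\PFA$, suitable countable elementary submodels of the universe already contain such a predicate.

Sections \ref{sec-prelim} and \ref{sec-hulls} collect material on towers of measures and on countable hulls. Section \ref{sec-main} states the main theorem and derives it from three lemmas. Two of these are proved in Section \ref{sec-F}, which contains our only use of $\PFA$. The third is proved in Section \ref{sec-iteration}, after preparatory work with strong cardinals in Section \ref{sec-strong}. No fine structure is used.

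\begin{rem}
The large cardinals in Theorem \ref{thm-con} are modest in this context: $\PFA$ already implies that there is an inner model with proper classes of Woodin and strong cardinals \cite{JSSS}. Our argument needs them in $V$, however, so it does not show that the consistency of $\PFA$ alone implies that of $\Sealing$.
\end{rem}

\begin{rem}
The plan of proving $\Sealing$ by representing a pointclass as a derived model comes from Sargsyan and Trang \cite{STiter} and M\"uller and Sargsyan \cite{MS}. So does the device of moving a universally Baire set below a large cardinal between genericity iterations. In those papers, either an iteration strategy or the closure of a supercompact ultrapower controls the sets created along the way. Here Lemmas \ref{lem-absorb} and \ref{lem-stable} do that work. We also use Steel's realizable genericity iterations \cite{SteelFree}, his observation that the stationary tower fixes Martin--Solovay trees (see \cite{Larson,SteelDMT}), and the guessing models of Viale and Weiss \cite{VW,Viale}. Derived models under $\PFA$ have been studied by Levinson, Trang and Wilson \cite{LT,LTW}, whose results concern the size of $\Theta$ and the axiom $\AD_\R$.
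\end{rem}

\section{Towers of measures, universally Baire sets, and sharps}\label{sec-prelim}

We work in $\ZFC$, write $\R$ for $\omega^\omega$, and follow the notation of \cite{LSW}. A set $A\subseteq\R$ belongs to $\uB_\kappa$ if $A=\p[T]$ for a pair of trees $(T,T')$ whose projections are complementary in every extension by a poset of size less than $\kappa$. In such an extension, $\p[T]$ is the \emph{canonical expansion} of $A$; it does not depend on the pair. Thus $\Gamma^\infty=\bigcap_\kappa\uB_\kappa$.

A \emph{measure} is a countably complete ultrafilter on a set $\gamma^n$, where $\gamma$ is an ordinal. If $\nu$ projects to $\mu$, then $i_{\mu,\nu}\colon\Ult(V,\mu)\to\Ult(V,\nu)$ is the natural embedding. A tower $\langle\mu_n:n<\omega\rangle$ is illfounded if there are ordinals $\alpha_n$ with $\alpha_{n+1}<i_{\mu_n,\mu_{n+1}}(\alpha_n)$ for all $n$. It is wellfounded if and only if every sequence of sets $K_n\in\mu_n$ has a \emph{thread}, that is, a $t$ with $t\restrict n\in K_n$ for all $n$. A tree of measures $\vec\mu=\langle\mu_s:s\in\omega^{<\omega}\rangle$ \emph{represents} the set
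\[\bS_{\vec\mu}=\{x\in\R:\langle\mu_{x\restrict n}:n<\omega\rangle\text{ is wellfounded}\}.\]
A set is \emph{$\kappa$-homogeneous} if it is represented by a tree of $\kappa$-complete measures.

Let $G\subseteq\Col(\omega,\less\lambda)$ be generic. Then $\R^*_G$ is the set of reals in the models $V[G\restrict\xi]$ for $\xi<\lambda$. The pointclass $\Hom^*_G$ consists of the expansions $A^*$ to $\R^*_G$ of the $\uB_\lambda$ sets $A$ of these models.

The next theorem lists standard results of Levy, Martin, Solovay, Steel and Woodin. See \cite{Larson,SteelDMT} and Sections 5 and 9 of \cite{LSW}.

\begin{thm}\label{thm-standard}\leavevmode
\begin{enumerate}
\item Let $g$ be generic for a poset of size less than $\kappa$. The $\kappa$-complete measures of $V[g]$ are exactly those generated by $\kappa$-complete measures of $V$, with which we identify them, and the maps $i_{\mu,\nu}\restrict\Ord$ are unchanged. If $\vec\mu\in V$ is a tree of $\kappa$-complete measures, then $\bS_{\vec\mu}\in\uB_\kappa$, and its canonical expansion is $(\bS_{\vec\mu})^{V[g]}$.
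\item If $\Lambda$ is a limit of Woodin cardinals, then every set in $\uB_\Lambda$ is $\kappa$-homogeneous for all $\kappa<\Lambda$.
\item If $\kappa$ is strong, then $\uB_\kappa=\Gamma^\infty$.
\item\label{item-wqo} If there is a proper class of Woodin cardinals and $A_k\in\Gamma^\infty$ for $k<\omega$, then there are $k<l$ such that $A_k$ is a continuous preimage of $A_l$.
\item\label{item-dm} If $\lambda$ is a limit of Woodin cardinals and of $\less\lambda$-strong cardinals, then $L(\Hom^*_G,\R^*_G)$ satisfies $\AD^++\AD_\R$, and its sets of reals are exactly the members of $\Hom^*_G$.
\end{enumerate}
\end{thm}

Part (\ref{item-wqo}) combines Wadge's lemma with the wellfoundedness of the Wadge order, both applied in $L(A,\R)$ for $A$ the join of the sets $A_k$.

We will need towers of measures from inner models, and it is convenient to remember only their action on the ordinals. For a Woodin cardinal $\delta$, let $\mathbb{Q}_{<\delta}$ be the countable stationary tower. A generic filter $G\subseteq\mathbb{Q}_{<\delta}$ induces an elementary embedding $j_G\colon V\to V_G$ with $j_G(\omega_1)=\delta=\omega_1^{V[G]}$, where $V_G$ is transitive and closed under countable sequences in $V[G]$. Every element of $V_G$ has the form $j_G(f)(j_G[u])$ with $f\in V$ and $u,\dom(f)\in V_\delta$ (see \cite{Larson}).

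\begin{defn}
Let $\Omega$ be an ordinal. A sequence $z$ of $\omega$ many functions from $\Omega$ to $\Omega$ \emph{descends} if there are $\alpha_n<\Omega$ with $\alpha_{n+1}<z(n)(\alpha_n)$ for all $n$. For a Woodin cardinal $\delta$, a function $e\colon\Omega\to\Omega$ is \emph{$\delta$-rigid} if $j_G(e)=e$ for every generic $G\subseteq\mathbb{Q}_{<\delta}$.
\end{defn}

If $\Omega$ is inaccessible, then a tower $\langle\mu_n:n<\omega\rangle\in V_\Omega$ is illfounded if and only if $\langle i_{\mu_n,\mu_{n+1}}\restrict\Omega:n<\omega\rangle$ descends. The following lemma is essentially Steel's.

\begin{lem}\label{lem-rigid}
Let $\delta$ be Woodin, let $\Omega>\delta$ be inaccessible, and let $M$ be an inner model of $\ZFC$ closed under $\delta$-sequences. If $\mu,\nu\in V_\Omega$ are $\delta^+$-complete measures of $M$ and $\nu$ projects to $\mu$, then $i^M_{\mu,\nu}\restrict\Omega$ is $\delta$-rigid.
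\end{lem}

\begin{proof}
By the closure of $M$, the map $j_G\restrict M$ is the generic ultrapower embedding of $M$ given by $G$. So we may assume that $M=V$. Write $j$ for $j_G$, and note that $j(\Omega)=\Omega$. Let $I$ be the set on which $\mu$ lives. For $H\colon j(I)\to\Ord$ in $V_G$, define $H^*\colon I\to\Ord$ in $V[G]$ by $H^*(t)=H(j(t))$.

Consider a subset $Y=j(f)(j[u])$ of $j(I)$. There is a $K\in\mu$ that is contained in or disjoint from each value of $f$, so $j(K)$ is contained in or disjoint from $Y$. Hence $Y\in j(\mu)$ if and only if $j^{-1}[Y]$ contains a member of $\mu$. It follows that $[H]_{j(\mu)}\mapsto[H^*]_\mu$ is well defined and order preserving.

To see that it is onto, let $h\colon I\to\Ord$. In $V[G]$, choose pairs $(f_t,u_t)$ with $h(t)=j(f_t)(j[u_t])$. Since $\mu$ is $\delta^+$-complete, there is a $K\in\mu$ such that $\vec f=\langle f_t:t\in K\rangle$ is in $V$ and $u_t$ has a constant value $u$ on $K$. Let $H(s)=j(\vec f)(s)(j[u])$ when this is defined and is an ordinal, and let $H(s)=0$ otherwise. Then $H^*$ agrees with $h$ on $K$.

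Thus $[H]_{j(\mu)}=[H^*]_\mu$ for all $H$, and likewise for $\nu$. The operation $H\mapsto H^*$ commutes with composition with the projection maps. Therefore $i^{V_G}_{j(\mu),j(\nu)}$ and $i_{\mu,\nu}$ agree on the ordinals.
\end{proof}

Finally we recall some facts about sharps (compare \cite{Solovay}). Let $\Gamma$ be a collection of sets of reals containing $\{x\}$ for each $x\in\bigcup\Gamma$, and write $L(\Gamma)$ for $L(\Gamma,\bigcup\Gamma)$. If there is a measurable cardinal, then $L(\Gamma)$ has a club class of indiscernibles over $\Gamma\cup\{\Gamma\}$ that contains all sufficiently large cardinals. Moreover, each element of $L(\Gamma)$ is definable from $\Gamma$, members of $\Gamma$ and indiscernibles. Let $\Gamma^\#$ be the set of pairs $(\varphi,\vec A)$, with $\vec A\in\Gamma^{<\omega}$, such that $L(\Gamma)\models\varphi[\Gamma,\vec A,\vec c\,]$ for increasing tuples $\vec c$ of indiscernibles. A map $e\colon\Gamma_0\to\Gamma_1$ \emph{preserves sharps} if
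\[(\varphi,\vec A)\in\Gamma_0^\#\iff(\varphi,e(\vec A))\in\Gamma_1^\#\]
for all $\varphi$ and $\vec A$. Such a map extends to an elementary embedding of $L(\Gamma_0)$ into $L(\Gamma_1)$.

Sharps are absolute to generic extensions. Suppose that a transitive set $P$, possibly in a generic extension of $V$, embeds elementarily into $V_\theta$ for a Woodin cardinal $\theta$. Then the iterates of $P$ by any one of its normal measures embed into iterates of $V_\theta$, and are wellfounded. So set-generic extensions of $P$ compute sharps correctly.

\section{Hulls and pullbacks}\label{sec-hulls}

Fix a Woodin cardinal $\theta$. A \emph{hull} is a countable $Y\prec V_\theta$. We write $\pi\colon P\to V_\theta$ for the inverse of its transitive collapse and $\bar a$ for $\pi^{-1}(a)$. Decorations on $Y$ carry over to $\pi$ and $P$. Unless we say otherwise, generic filters over $P$ are taken in $V$, and posets are infinite.

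Let $\alpha\in Y$ be a limit ordinal. A hull $Y'$ \emph{extends $Y$ above $\alpha$} if $Y\subseteq Y'$ and $Y'\cap V_\alpha=Y\cap V_\alpha$. The induced embedding $i\colon P\to P'$ is then the identity on $V^P_{\bar\alpha}=V^{P'}_{\bar\alpha}$. A $P$-generic filter $g$ is \emph{below $\alpha$} if its poset is in $V^P_{\bar\alpha}$. In this case $g$ is $P'$-generic, $i$ lifts to an elementary embedding $i\colon P[g]\to P'[g]$, and these two models have the same reals.

Iteration trees enter only through the next theorem. It combines Neeman's genericity iterations \cite[Theorem 7.16]{Neeman} with the existence of realizable branches \cite[Theorem 3.12]{MartinSteel}, as in \cite{SteelFree} and the proof of \cite[Lemma 6.6]{LSW}.

\begin{thm}[Neeman, Martin--Steel]\label{thm-neeman}
Let $Y$ be a hull, let $\alpha<\delta$ be in $Y$ with $\alpha$ a limit ordinal and $\delta$ Woodin, and let $x$ be a hereditarily countable set. Then there are an extension $Y'$ of $Y$ above $\alpha$ and a $P'$-generic filter $h\subseteq\Col(\omega,i(\bar\delta))$ with $x\in P'[h]$.
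\end{thm}

\begin{lem}\label{lem-tower}
Let $Y$ be a hull and let $g\subseteq\mathbb{P}$ be $P$-generic. Let $z\in P[g]$ be a tower of measures that are $|\mathbb{P}|^+$-complete in $P$. Then $z$ is wellfounded in $P[g]$ if and only if $\pi\circ z$ is wellfounded in $V$.
\end{lem}

\begin{proof}
If ordinals $\alpha_n$ witness that $z$ is illfounded, then the ordinals $\pi(\alpha_n)$ witness that $\pi\circ z$ is.

Suppose that $z$ is wellfounded. Its range is covered by a set $\U\in P$ of $|\mathbb{P}|^+$-complete measures that has size at most $|\mathbb{P}|$ in $P$. Work in $P$. The completeness of a nonprincipal measure is a measurable cardinal, so the members of $\U$ are $(2^{|\mathbb{P}|})^+$-complete. For each illfounded tower from $\U$, choose a sequence of measure one sets with no thread. For $\mu\in\U$, let $K_\mu\in\mu$ be the intersection of the chosen sets that belong to $\mu$. Then every tower from $\U$ with a thread through the sets $K_\mu$ is wellfounded. By elementarity, the same holds in $V$ for $\pi(\U)$ and the image of $\langle K_\mu:\mu\in\U\rangle$. Now $z$ has such a thread $t$ in $P[g]$, and $\pi\circ t$ is one for $\pi\circ z$.
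\end{proof}

\begin{defn}
Let $Y$ be a hull, let $g$ be $P$-generic, and let $A\in P[g]$ be a set of reals. A \emph{good system} for $A$ is a tree of measures $\vec\mu\in P[g]$ representing $A$ in $P[g]$ whose measures are $\bar\delta^+$-complete, for some Woodin cardinal $\delta\in Y$ such that $g$ is below $\delta$. The \emph{pullback} of $A$ is the set $A^\pi=\bS_{\pi\circ\vec\mu}$, computed in $V$.
\end{defn}

If $\Lambda\in Y$ is a limit of Woodin cardinals and $g$ is below $\Lambda$, then every set in $\uB_{\bar\Lambda}^{P[g]}$ has a good system.

\begin{lem}\label{lem-pullback}
Suppose that $A\in P[g]$ has a good system.
\begin{enumerate}
\item The set $A^\pi$ does not depend on the system, and $A^\pi\cap P[g]=A$. If the complement of $A$ in $P[g]$ also has a good system, then its pullback is $\R\setminus A^\pi$.
\item\label{item-invariance} Let $\alpha<\Lambda$ be in $Y$, where $\Lambda$ is a limit of Woodin cardinals, $g$ is below $\alpha$, and $A\in\uB_{\bar\Lambda}^{P[g]}$. Let $Y'$ extend $Y$ above $\alpha$, and let $g'$ be $P'$-generic and below $\Lambda$, with $g\in P'[g']$. If $A'$ is the canonical expansion of $i(A)$ to $P'[g']$, then $(A')^{\pi'}=A^\pi$. In particular, $A'=A^\pi\cap P'[g']$.
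\end{enumerate}
\end{lem}

\begin{proof}
(1) Lemma \ref{lem-tower} gives $A^\pi\cap P[g]=A$. Let $\delta\in Y$ be the least Woodin cardinal such that $g$ is below $\delta$, and let $x\in\R$. Apply Theorem \ref{thm-neeman} at $\delta$, above the poset of $g$, to get $Y'$ and $h$ with $(g,x)\in P'[h]$. The model $P'[h]$ is an extension of $P'[g]$ by a poset of size at most $i(\bar\delta)$. So for every good system $\vec\mu$ for $A$, the tree $i\circ\vec\mu$ represents the canonical expansion of $i(A)$ in $P'[h]$. By Lemma \ref{lem-tower} for $Y'$, the real $x$ is in this expansion if and only if $x\in\bS_{\pi\circ\vec\mu}$. The remaining assertions follow.

(2) The good system $i\circ\vec\mu$ shows that $i(A)^{\pi'}=A^\pi$. In $P'[g]$, choose a system for $i(A)$ that is complete enough to be a good system for $A'$ in $P'[g']$, and apply (1).
\end{proof}

\begin{rem}\label{rem-pullback}
By Theorem \ref{thm-neeman}, every real lies in some model $P'[g']$ as in part (\ref{item-invariance}). Thus pullbacks inherit the pointwise properties of canonical expansions. In particular $\emptyset^\pi=\emptyset$, we have $\{x\}^\pi=\{x\}$ for reals $x\in P[g]$, and pullbacks commute with preimages under continuous functions coded in $P[g]$.
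\end{rem}

The sets that we need to recognize as pullbacks will come to us in the following form. For a function $f$ on $\omega^{<\omega}$ and a real $x$, let $f_x=\langle f(x\restrict(n+1)):n<\omega\rangle$.

\begin{defn}
Let $Y$ be a hull, let $\E\in Y$ be a set of functions from $\Omega$ to $\Omega$, and let $g$ be $P$-generic. A set $B\subseteq\R$ is \emph{$\E$-presented in $P[g]$} if there are $f^+,f^-\colon\omega^{<\omega}\to\bar\E$ in $P[g]$ such that, for every real $x$ of $V$,
\[x\in B\iff\pi\circ f^+_x\text{ descends},\qquad x\notin B\iff\pi\circ f^-_x\text{ descends}.\]
\end{defn}

\section{A model of $\Sealing$}\label{sec-main}

\begin{mainthm*}
Assume that $\PFA$ holds and that there is a proper class of Woodin cardinals. Let $\lambda$ be a limit of strong cardinals, and let $V[g]$ be a set-generic extension in which $\lambda$ is countable.
\begin{enumerate}
\item The model $L(\Gamma^\infty,\R)^{V[g]}$ satisfies $\AD^++\AD_\R$.
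\item Its sets of reals are exactly the universally Baire sets of $V[g]$.
\item For every set-generic extension $V[g][h]$, canonical expansion extends to an elementary embedding of $L(\Gamma^\infty,\R)^{V[g]}$ into $L(\Gamma^\infty,\R)^{V[g][h]}$.
\end{enumerate}
Consequently $\Sealing$ holds in $V[g]$.
\end{mainthm*}

The last sentence follows because $\lambda$ remains countable in all further extensions. We assume the hypotheses of the theorem for the rest of the paper. We may take $\lambda$ to be the supremum of an increasing sequence $\vec\kappa=\langle\kappa_n:n<\omega\rangle$ of strong cardinals. Each $\kappa_n$ is a limit of Woodin cardinals, and so is $\lambda$. Fix a Woodin cardinal $\theta_0>\lambda$. A \emph{small hull} is a countable $Y\prec V_{\theta_0}$ with $\vec\kappa\in Y$.

The proof rests on three lemmas, which we state here under the numbers of their later proofs.

\begin{lem*}[\ref{lem-absorb}]
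Let $\delta$ be Woodin, let $\E$ be a nonempty set of $\delta$-rigid functions from $\Omega$ to $\Omega$, and let $\Lambda$ be a limit of Woodin cardinals. Let $\theta$ be Woodin, with $\E,\Lambda,a\in V_\theta$. Then there are a hull $X\prec V_\theta$ containing $\E$, $\Lambda$ and $a$, with collapse $P$, and a countable transitive model $N$ of $\ZFC$ with $P\in N$, such that the following holds. Whenever $g$ is $N$-generic for a poset in $V^P_{\bar\Lambda}$, every set that is $\E$-presented in $P[g]$ is the pullback of a member of $\uB_{\bar\Lambda}^{P[g]}$.
\end{lem*}

\begin{lem*}[\ref{lem-hom-ub}]
Let $\delta$ be Woodin and let $g$ be $V$-generic for a poset in $V_\delta$. In $V[g]$, if a set of reals and its complement are both $\delta^+$-homogeneous, then they are universally Baire.
\end{lem*}

For small hulls $X$ and $Y$, say that $Y$ is \emph{$(X,m)$-admissible} if
\[X\cap V_\lambda\subseteq Y\quad\text{and}\quad Y\cap V_{\kappa_m+\omega}=X\cap V_{\kappa_m+\omega}.\]

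\begin{lem*}[\ref{lem-witness}]
For every small hull $X$ there are $m<\omega$ and $\Delta\subseteq\mathcal{P}(\R)$ with the following properties. First, $L(\Delta,\R)$ satisfies $\AD^++\AD_\R$ and its sets of reals are exactly the members of $\Delta$. Second, suppose that $Y$ is $(X,m)$-admissible with uncollapse map $\pi\colon P\to V_{\theta_0}$, that $g$ is $P$-generic and below $\lambda$, and that $\vec A$ is a finite sequence from $\uB_{\bar\lambda}^{P[g]}$. Then:
\begin{enumerate}
\item the entries of $\vec A^\pi$ are in $\Delta$;
\item if $(\varphi,\vec A^\pi,B)\in\Delta^\#$ for some $B\in\Delta$, then there is a $\zeta<\bar\lambda$ such that, for every $P[g]$-generic $h\subseteq\Col(\omega,\zeta)$, some $C\in\uB_{\bar\lambda}^{P[g][h]}$ satisfies $(\varphi,\vec A^\pi,C^\pi)\in\Delta^\#$.
\end{enumerate}
\end{lem*}

\begin{proof}[Proof of the Main Theorem]
Parts (1) and (2) are statements about $(\Gamma^\infty)^\#$ in $V[g]$. For part (3) it is enough to show that canonical expansion preserves sharps. Suppose that a condition $r$ in an iteration $\mathbb{P}*\dot{\mathbb{Q}}$ forces that $\lambda$ is countable after the first step and that one of these three statements about sharps fails. We make the following choices, in order.
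\begin{itemize}
\item Let $\delta_0$ be the least Woodin cardinal, so $\delta_0<\kappa_0$. Let $\delta>\theta_0$ be Woodin with $\mathbb{P}*\dot{\mathbb{Q}}\in V_\delta$.
\item Let $\Lambda>\delta$ be a limit of Woodin cardinals such that $\mathbb{P}$ and $\mathbb{P}*\dot{\mathbb{Q}}$ both force $\uB_\Lambda=\Gamma^\infty$.
\item Let $\eta>\Lambda$ be an inaccessible cardinal such that both posets force every universally Baire set to be represented by a tree of $\delta^+$-complete measures from $V_\eta$.
\item For each $n$, let $j_n\colon V\to M_n$ be an extender ultrapower with critical point $\kappa_n$ such that $V_\eta\subseteq M_n$, $j_n(\kappa_n)\geq\eta$, and $M_n$ is closed under $\kappa_n$-sequences.
\item Let $\Omega$ be an inaccessible cardinal above all $j_n(\theta_0)$. Let $\E$ be the set of maps $i^{M_n}_{\mu,\nu}\restrict\Omega$, where $n<\omega$ and $\mu,\nu\in j_n(V_{\theta_0})$ are $\delta_0^+$-complete measures of $M_n$ with $\nu$ projecting to $\mu$.
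\end{itemize}
By Lemma \ref{lem-rigid}, the members of $\E$ are $\delta_0$-rigid. Let $\theta$ be a Woodin cardinal above the ranks of all these objects, each $j_n$ being represented by its extender. Apply Lemma \ref{lem-absorb} to get $X$, $\pi\colon P\to V_\theta$ and $N$, where $X$ contains $r$, $\vec\kappa$, $\theta_0$, the iteration, and everything just chosen. Then $X_0=X\cap V_{\theta_0}$ is a small hull. Let $m$ and $\Delta$ be given by Lemma \ref{lem-witness} for $X_0$, and write $j\colon V\to M$ for $j_{m+1}\colon V\to M_{m+1}$.

Let $g*h$ be $N$-generic for $\pi^{-1}(\mathbb{P}*\dot{\mathbb{Q}})$, with $\bar r\in g*h$. Let $H$ be either $g$ or $g*h$, and put $W=P[H]$ and $\Gamma_W=\uB_{\bar\Lambda}^W$.

\begin{claim*}
Let $\vec A$ be a finite sequence from $\Gamma_W$. The entries of $\vec A^\pi$ are in $\Delta$. If $(\varphi,\vec A^\pi,B)\in\Delta^\#$ for some $B\in\Delta$, then this holds for some $B$ that is the pullback of a member of $\Gamma_W$.
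\end{claim*}

\begin{proof}
Let $Q=\pi^{-1}(j(V_{\theta_0}))$, a transitive model of $\ZFC$ that includes $V^P_{\bar\eta}$. The entries of $\vec A$ and their complements have good systems in $V^P_{\bar\eta}[H]$, and hence in $Q[H]$. Lemma \ref{lem-hom-ub}, with conclusion ``belong to $\uB_\lambda$,'' holds in $V_{\theta_0}$. By elementarity, the entries of $\vec A$ belong to $\uB_{\pi^{-1}(j(\lambda))}$ in $Q[H]$.

The set $\pi^{-1}(j[V_\lambda])$ has size $\bar\lambda$ in $P$, so it is countable in $W$. In $W$, take a countable elementary substructure of $(Q[H],\in,Q)$ that includes this set and contains $H$, its poset, $\pi^{-1}(j(\vec\kappa))$, $\vec A$ and the good systems just mentioned. Let
\[\sigma\colon P_1[H_1]\to Q[H]\]
invert its transitive collapse. Thus $\sigma\in W$, and $P_1[H_1]$ is countable in $W$. The map $\pi_1=\pi\circ(\sigma\restrict P_1)$ is an elementary embedding of $P_1$ into $j(V_{\theta_0})$. Its range $Y_1$ is countable, so it belongs to $M$ and is a small hull there.

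Since $X_0$ is countable, $j(X_0)=j[X_0]$. By construction,
\[j[X\cap V_\lambda]\subseteq Y_1\subseteq X.\]
As $j$ is the identity on $V_{\kappa_m+\omega}$, it follows that $Y_1$ is $(j(X_0),m)$-admissible in $M$. Also $j$ fixes $\Delta$ and $\Delta^\#$. So we may apply Lemma \ref{lem-witness} to $Y_1$ and $H_1$ in $M$, with the same pointclass $\Delta$.

Let $\vec A_1=\sigma^{-1}(\vec A)$. If $\vec\mu$ is one of our good systems, then $\pi_1\circ\sigma^{-1}(\vec\mu)=\pi\circ\vec\mu$. This tree of measures lies in $V_\eta$, so it represents the same set in $M$ as in $V$. Hence $\vec A_1^{\pi_1}$, computed in $M$, equals $\vec A^\pi$. The first assertion follows.

For the second, take $\zeta$ as in Lemma \ref{lem-witness}. Since $P_1[H_1]$ is countable in $W$, there is a $P_1[H_1]$-generic $h_1\subseteq\Col(\omega,\zeta)$ in $W$. We obtain $C\in P_1[H_1][h_1]$ whose pullback $B=C^{\pi_1}$, computed in $M$, satisfies $(\varphi,\vec A^\pi,B)\in\Delta^\#$. In $P_1[H_1][h_1]$, choose good systems $\vec\nu^{\,-}$ for $C$ and $\vec\nu^{\,+}$ for its complement. By Lemma \ref{lem-pullback} in $M$, the trees $\pi_1\circ\vec\nu^{\,-}$ and $\pi_1\circ\vec\nu^{\,+}$ represent $B$ and $\R\setminus B$ in $M$. The function $\iota(\mu,\nu)=i^M_{\mu,\nu}\restrict\Omega$, on the pairs used to define $\E$, is in $X$. So in $W$ we can define
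\[f^\pm(s^\frown k)=\bar\iota\big(\sigma(\nu^\pm_s),\sigma(\nu^\pm_{s^\frown k})\big)\qquad(s\in\omega^{<\omega},\ k<\omega),\]
with $f^\pm(\emptyset)$ arbitrary. These functions show that $B$ is $\E$-presented in $W$. By the choice of $X$ and $N$, the set $B$ is the pullback of a member of $\Gamma_W$.
\end{proof}

Let $K$ be the class of sets definable in $L(\Delta,\R)$ from $\Delta$, indiscernibles, and pullbacks of members of $\Gamma_W$. Every element of $L(\Delta,\R)$ is ordinal definable there from $\Delta$ and a member of $\Delta$. So the claim and the Tarski--Vaught test give
\[K\prec L(\Delta,\R)\quad\text{and}\quad K\cap\Delta=\{A^\pi:A\in\Gamma_W\}.\]
Each real of $W$ is in $K$, by Remark \ref{rem-pullback}. Conversely, if $x\in K$ is a real, then $\{x\}=A^\pi$ for some $A\in\Gamma_W$. This $A$ is nonempty and contained in $A^\pi$, so $x\in W$. Since $A^\pi\cap W=A$ for all $A\in\Gamma_W$, the transitive collapse of $K$ is $L(\Gamma_W)$, and the inverse of the collapse sends $A$ to $A^\pi$. It fixes every sufficiently large cardinal $c$, because $K$ contains $c$ and has $c$ many ordinals below $c$. Therefore
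\[A\mapsto A^\pi\text{ is a sharp-preserving map from }\Gamma_W\text{ to }\Delta.\]

This holds both for $W=P[g]$ and for $W=P[g][h]$, and both models compute sharps correctly. By the properties of $L(\Delta,\R)$, statements (1) and (2) hold in $P[g]$. By Lemma \ref{lem-pullback}(\ref{item-invariance}), a set in $\Gamma_{P[g]}$ has the same pullback as its canonical expansion to $P[g][h]$. So canonical expansion preserves sharps. This contradicts $\bar r\in g*h$.
\end{proof}

\section{The predicate $F$ under $\PFA$}\label{sec-F}

An elementary submodel $Z$ of $H_\theta$ is \emph{guessing} if the following holds for all $u\in Z$ and $d\subseteq u$: if $d\cap c\in Z$ for every countable $c\in Z$, then $d\cap Z=e\cap Z$ for some $e\subseteq u$ in $Z$. It is \emph{internally club} if $Z\cap[Z]^\omega$ contains a club subset of $[Z]^\omega$. We use $\PFA$ only through the following result \cite[Theorem 4.4]{Viale}, which rests on \cite{VW} and on work of Krueger.

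\begin{thm}[Viale]\label{thm-viale}
Assume $\PFA$. For every regular $\theta\geq\omega_2$, stationarily many $Z\prec H_\theta$ of size $\omega_1$ are guessing and internally club.
\end{thm}

Through Lemma \ref{lem-absorb}, fix $\delta$, $\Omega$, $\E$, $\Lambda$, $\theta$ and $a$ as in the statement of that lemma in Section \ref{sec-main}. Note that $V_\theta=H_\theta$.

If $z\in\E^\omega$ descends, let $\lb(z)\in\Omega^\omega$ be the lexicographically least witness. Let $R(z,w,n)$ say that $z$ and $w$ both descend and $\lb(z)(n)\leq\lb(w)(n)$. By the absoluteness of wellfoundedness, $R$ is absolute between transitive models of $\ZFC$ containing $z$ and $w$. It codes a semiscale on the set of descending sequences.

Let $\C=\Col(\omega,\Lambda)=\Lambda^{<\omega}$. Let $\Nm$ be the set of partial functions $\dot z\colon\C\times\omega\to\E$ such that, for each $n$, the function $\dot z(\cdot,n)$ has dense open domain and its value is preserved when a condition is extended. We regard these as names, so that every element of $\E^\omega$ in an extension by $\C$ has the form $\dot z_h$.

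Let $Y\prec V_\theta$ contain $\C$ and $\Nm$. If $\dot z\in\Nm\cap Y$, then $\dot z_h\in\E^\omega$ is defined for every sufficiently generic filter $h$ on $\C\cap Y$. When $Y$ is countable, ``for almost all $h$'' means for all filters on $\C\cap Y$ that meet some fixed countable family of dense subsets of $\C\cap Y$.

\begin{defn}
Let $F\subseteq\C\times\Nm\times\Nm\times\omega$. A hull $Y$ containing $\C$ and $\Nm$ is \emph{$F$-correct} if for almost all $h$, for all $\dot z,\dot w\in\Nm\cap Y$ and all $n$,
\[R(\dot z_h,\dot w_h,n)\iff\exists p\in h\ (p,\dot z,\dot w,n)\in F.\]
\end{defn}

For $Z\prec V_\theta$ of size $\omega_1$ containing $\C$ and $\Nm$, let $F_Z$ be the set of $(p,\dot z,\dot w,n)\in Z\cap(\C\times\Nm\times\Nm\times\omega)$ such that $p$ forces $R(\dot z_h,\dot w_h,n)$ over $V$ in the poset $\C\cap Z$.

\begin{lem}\label{lem-club}
For such a $Z$, club many countable subsets of $Z$ are $F_Z$-correct.
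\end{lem}

\begin{proof}
Write $Z$ as the union of a continuous chain $\langle Y_\alpha:\alpha<\omega_1\rangle$ of countable elementary submodels containing $\C$ and $\Nm$. Suppose that the set of $\alpha$ for which $Y_\alpha$ is not $F_Z$-correct is stationary. Let $G\subseteq\mathbb{Q}_{<\delta}$ be generic and contain this set, and let $j=j_G$. The $\omega_1^V$-th term of the image of the chain is $j[Z]$. So $j[Z]$ is not $j(F_Z)$-correct in $V_G$.

On the other hand, $(2^{\omega_1})^V<\delta$. So the sets $j[D]$, for $D\in V$ dense in $\C\cap Z$, form a countable family in $V_G$ of dense subsets of $j(\C)\cap j[Z]$. A filter $h'\in V_G$ meeting them all has the form $j[h]$, with $h$ a $V$-generic filter on $\C\cap Z$. For $\dot z\in\Nm\cap Z$, rigidity gives
\[j(\dot z)_{h'}(n)=j(\dot z_h(n))=\dot z_h(n).\]
Since $R$ is absolute between $V_G$, $V[G]$ and $V[h]$, it follows that $V_G$ satisfies $R(j(\dot z)_{h'},j(\dot w)_{h'},n)$ if and only if $(p,\dot z,\dot w,n)\in F_Z$ for some $p\in h$. This holds if and only if $(p',j(\dot z),j(\dot w),n)\in j(F_Z)$ for some $p'\in h'$. Thus $j[Z]$ is $j(F_Z)$-correct in $V_G$, a contradiction.
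\end{proof}

\begin{lem}\label{lem-F}
There are a set $F$ and an $F$-correct hull $X$ with $F,\E,\Lambda,a\in X$.
\end{lem}

\begin{proof}
Let $Z$ be given by Theorem \ref{thm-viale}, with $\E,\Lambda,a\in Z$. Let $\mathcal{C}\subseteq[Z]^\omega$ be a club consisting of $F_Z$-correct elementary substructures of $(Z,\in,F_Z)$ that belong to $Z$.

Let $Y\in\mathcal{C}$. We claim that a tuple $(p,\dot z,\dot w,n)\in Y\cap(\C\times\Nm\times\Nm\times\omega)$ is in $F_Z$ if and only if $R(\dot z_h,\dot w_h,n)$ holds for almost all $h$ containing $p$. The forward direction follows from correctness. If the tuple is not in $F_Z$, then there is a $q\leq p$ in $Z$ such that no $q'\leq q$ has $(q',\dot z,\dot w,n)\in F_Z$. By elementarity there is such a $q$ in $Y$. By correctness, $R(\dot z_h,\dot w_h,n)$ fails for almost all $h$ containing $q$. This proves the claim.

So $F_Z\cap Y$ is definable in $V_\theta$ from $Y$, $\C$ and $\Nm$, and therefore belongs to $Z$. Every countable $c\in Z$ is included in some $Y\in\mathcal{C}$, so $F_Z\cap c\in Z$. Since $Z$ is guessing, there is an $F\in Z$ with $F\cap Z=F_Z$. Any $X\in\mathcal{C}$ containing $F$, $\E$, $\Lambda$ and $a$ is as required.
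\end{proof}

Fix such $F$ and $X$, with uncollapse map $\pi\colon P\to V_\theta$. Let $N$ be a countable transitive model of $\ZFC$ containing $P$ and the $\pi$-preimages of countably many dense sets witnessing the correctness of $X$. The next proof is the symmetry argument of \cite[Theorem 4.2]{LSW}, carried out over $P$.

\begin{lem}\label{lem-tree}
There is a tree $S\in X$ on $\E\times\Ord$ with the following properties.
\begin{enumerate}
\item If $h\subseteq\bar\C$ is $N$-generic and $z\in\bar\E^\omega\cap P[h]$, then $z\in\p[\bar S]$ if and only if $\pi\circ z$ descends.
\item In $V$, every member of $\p[S]$ descends.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h\subseteq\bar\C$ be $N$-generic. In $P[h]$, define
\[R^h=\{(\dot z_h,\dot w_h,n):\exists p\in h\ (p,\dot z,\dot w,n)\in\bar F\}.\]
By correctness, for $z,w\in\bar\E^\omega\cap P[h]$ we have $(z,w,n)\in R^h$ if and only if $R(\pi\circ z,\pi\circ w,n)$. So $P[h]$ contains the set $D^h$ of those $z\in\bar\E^\omega\cap P[h]$ for which $\pi\circ z$ descends. For each $n$, it also contains the prewellordering of $D^h$ induced by $z\mapsto\lb(\pi\circ z)(n)$. Let $\rho_n$ be the rank function of this prewellordering, and put
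\[S^h=\{(z\restrict n,\langle\rho_0(z),\dots,\rho_{n-1}(z)\rangle):z\in D^h,\ n<\omega\}.\]
Clearly $D^h\subseteq\p[S^h]$. Conversely, let $(z,t)\in P[h]$ be a branch of $S^h$, and choose $z_n\in D^h$ witnessing that $(z\restrict n,t\restrict n)\in S^h$. For each $k$, the ordinal $\alpha_k=\lb(\pi\circ z_n)(k)$ is the same for all $n>k$. Taking $n>k+1$ shows that $\alpha_{k+1}<\pi(z(k))(\alpha_k)$. So $z\in D^h$.

There is a single name $\dot S\in P$ for the trees $S^h$, as they are defined uniformly from $\bar F$ and $h$. But $R^h$, and hence $S^h$, depends only on $\pi$ and the model $P[h]$. Every condition $q$ belongs to a finite modification $h'$ of $h$, which is $N$-generic and has $P[h']=P[h]$. So if $q$ forces a node into $\dot S$, then that node is in $S^{h'}=S^h$. Therefore $S^h$ is the set $\bar S\in P$ of nodes forced into $\dot S$ by some condition, whatever the $N$-generic filter $h$. This proves (1), with $S=\pi(\bar S)$.

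By elementarity it suffices to prove (2) for sequences $z\in X$. For these, $z=\pi\circ\bar z$ and $\bar z\in\p[\bar S]$, so (1) applies.
\end{proof}

\begin{lem}\label{lem-absorb}
Let $X$ and $N$ be as above, and let $g$ be $N$-generic for a poset in $V^P_{\bar\Lambda}$. Every set $B$ that is $\E$-presented in $P[g]$ is the pullback of a member of $\uB_{\bar\Lambda}^{P[g]}$.
\end{lem}

\begin{proof}
Let $f^+,f^-\in P[g]$ present $B$. In $P[g]$, define trees on $\omega\times\Ord$ by
\[T^\pm=\{(s,t):(\langle f^\pm(s\restrict(k+1)):k<|s|\rangle,t)\in\bar S\}.\]
In $P$, the product of the poset of $g$ with $\bar\C$ is forcing equivalent to $\bar\C$. So if $h\subseteq\bar\C$ is $N[g]$-generic, then $P[g][h]=P[h']$ for some $N$-generic $h'\subseteq\bar\C$. By Lemma \ref{lem-tree}(1), in $P[g][h]$ the trees $T^+$ and $T^-$ project to $B\cap P[g][h]$ and its complement. Every condition belongs to such an $h$. So in $P[g]$ it is forced by $\bar\C$ that the two projections are complementary. Hence $A=\p[T^+]^{P[g]}$ is in $\uB_{\bar\Lambda}^{P[g]}$.

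Let $x\in\R$. By Theorem \ref{thm-neeman}, $x$ lies in a model $P'[g']$ as in Lemma \ref{lem-pullback}(\ref{item-invariance}). If $x\in A^\pi$, then $x\in\p[i(T^+)]$, so $i\circ f^+_x\in\p[i(\bar S)]$. Applying $\pi'$ pointwise to a branch gives $\pi\circ f^+_x\in\p[S]$. By Lemma \ref{lem-tree}(2) this sequence descends, so $x\in B$. If $x\notin A^\pi$, the same argument with $T^-$ gives $x\notin B$. Thus $A^\pi=B$.
\end{proof}

\begin{lem}\label{lem-hom-ub}
Let $\delta$ be Woodin and let $g$ be $V$-generic for a poset in $V_\delta$. In $V[g]$, if a set of reals and its complement are both $\delta^+$-homogeneous, then they are universally Baire.
\end{lem}

\begin{proof}
Otherwise there are a condition $q$, a limit $\Lambda>\delta$ of Woodin cardinals, and an inaccessible $\Omega>\delta$ such that $q$ forces the following: some set outside $\uB_\Lambda$ and its complement are represented by trees of $\delta^+$-complete measures from $V_\Omega$. Let $\E$ be the set of maps $i_{\mu,\nu}\restrict\Omega$ for such measures. These maps are $\delta$-rigid by Lemma \ref{lem-rigid}.

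Take $X$ and $N$ as in Lemma \ref{lem-absorb}, with all these objects in $X$. Let $g$ now be $N$-generic with $\bar q\in g$, and let $A\in P[g]$ be a counterexample as forced by $\bar q$. The two trees of measures are good systems. By Lemma \ref{lem-pullback}(1), their images under $\pi$ represent $A^\pi$ and its complement. So $A^\pi$ is $\E$-presented in $P[g]$, and hence is the pullback of some $A'\in\uB_{\bar\Lambda}^{P[g]}$. But $A'=A^\pi\cap P[g]=A$, a contradiction.
\end{proof}

\section{Reflection below strong cardinals}\label{sec-strong}

In the last two sections all hulls are small. For a hull $Y$, let
\[\Delta(Y)=\{A^\pi:A\in\uB_{\bar\lambda}^{P[g]}\text{ for some $P$-generic $g$ below }\lambda\}.\]
Members of $\Delta(Y)$ are $\kappa_0$-homogeneous, and hence universally Baire.

\begin{lem}\label{lem-reflect}
Let $X$ and $Y$ be hulls with $X\cap V_{\kappa_n+\omega}\subseteq Y$. Let $A\in\Delta(X)$, and let $\alpha\in Y\cap\kappa_n$ be a limit ordinal. Then $A\in\Delta(Y')$ for some extension $Y'$ of $Y$ above $\alpha$.
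\end{lem}

\begin{proof}
Write $\kappa$ for $\kappa_n$. Call an $\omega$-sequence $t$ a \emph{code} if
\begin{itemize}
\item $t(0)<t(1)$ are Woodin cardinals greater than $\alpha$,
\item $t(2)$ is a set of fewer than $t(0)$ many $t(1)^+$-complete measures, and
\item the remaining terms belong to $t(2)$ and list, in a fixed order, two trees of measures representing $A$ and $\R\setminus A$.
\end{itemize}
There is a code $t$ with $t(0)>\kappa$ all of whose terms are in $X$. To see this, write $A$ as the pullback of a set $A_0$ in an extension of the collapse of $X$ by a filter $g$ below $\lambda$. Choose Woodin cardinals $t(0)<t(1)$ in $X\cap(\kappa,\lambda)$ with $g$ below $t(0)$. Choose sufficiently complete good systems for $A_0$ and its complement. Cover their measures by a ground model set of such measures that is no larger than the poset of $g$, and apply the uncollapse map.

Choose a limit ordinal $\eta\in X$ with $t(1),t(2)\in V_\eta$. Choose an extender in $X$ whose ultrapower $j\colon V\to M$ has critical point $\kappa$, with $V_{\eta+2}\subseteq M$ and $j(\kappa)>\eta$. Then $j$ fixes $A$ and $\alpha$, and $t$ is a code in $M$. For $k<\omega$, let
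\[U_k=\{Z\subseteq V_\kappa:t\restrict k\in j(Z)\}.\]
Each $U_k$ is a $\kappa$-complete ultrafilter in $X\cap V_{\kappa+\omega}$, and so is in $Y$. Let $Z_k=\bigcap(U_k\cap Y)$, a member of $U_k$. In $M$, the code $t$ satisfies $t\restrict k\in j(Z_k)$ for all $k$. By elementarity there is a code $t'$ in $V$ with $t'\restrict k\in Z_k$ for all $k$. Let
\[Y_1=\{f(t'\restrict k):k<\omega\text{ and }f\in Y\text{ is a function on }V_\kappa\}.\]
Then $Y_1$ is a hull that includes $Y$ and contains every term of $t'$. Suppose that $f(t'\restrict k)\in V_\alpha$. The set $f^{-1}[V_\alpha]$ is in $Y$ and contains $t'\restrict k$, so it is in $U_k$. By $\kappa$-completeness, $f$ is constant on a set in $U_k\cap Y$, and so $f(t'\restrict k)\in Y$. Thus $Y_1$ extends $Y$ above $\alpha$.

Let $u\in Y_1$ be an enumeration of $t'(2)$ by an ordinal $\zeta<t'(0)$. Let $x(k)$ be the index of $t'(k+3)$ in $u$, as collapsed into $P_1$. Apply Theorem \ref{thm-neeman} at $t'(0)$ to get an extension $Y'$ of $Y_1$, above a limit ordinal greater than $\alpha$ and $\zeta$, and a filter $h$ with $x\in P'[h]$. The induced embedding fixes each $x(k)$. So $P'[h]$ contains the two trees of measures that $\pi'$ maps pointwise to those listed by $t'$.

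Since $h$ is below $t'(1)$, Lemma \ref{lem-tower} shows that these are good systems for $A'=A\cap P'[h]$ and its complement. Clearly $(A')^{\pi'}=A$. Finally, by Lemma \ref{lem-hom-ub} and the elementarity of $\pi'$, the set $A'$ belongs to $\uB_{(\pi')^{-1}(\lambda)}$ in $P'[h]$. So $A\in\Delta(Y')$.
\end{proof}

Extending a hull can create new pullbacks, and we have no iteration strategy with which to control them. The next lemma bounds them by comparing different strong cardinals.

\begin{lem}\label{lem-stable}
For every hull $X$ there are $m<\omega$ and $\Delta\subseteq\Gamma^\infty$ such that every $(X,m)$-admissible hull $Y$ has the following properties.
\begin{enumerate}
\item $\Delta(Y)\subseteq\Delta$.
\item For every $A\in\Delta$ and every limit ordinal $\alpha\in Y\cap\lambda$, there is an extension $Y'$ of $Y$ above $\alpha$ with $A\in\Delta(Y')$.
\end{enumerate}
\end{lem}

\begin{proof}
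For a hull $X$, let $\Delta_n(X)$ consist of the sets $A$ with the following property: for every hull $Y\supseteq X\cap V_{\kappa_n+\omega}$ and every limit ordinal $\alpha\in Y\cap\kappa_n$, some extension $Y'$ of $Y$ above $\alpha$ has $A\in\Delta(Y')$. This is a subset of $\Gamma^\infty$ that depends only on $X\cap V_{\kappa_n+\omega}$. Lemma \ref{lem-reflect} says that $\Delta(X)\subseteq\Delta_n(X)$.

We have $\Delta_{n+1}(X)\subseteq\Delta_n(X)$. Indeed, let $A\in\Delta_{n+1}(X)$, and apply the definition with $Y=X$ and $\alpha=\kappa_n+\omega$. For the resulting hull $Y'$,
\[A\in\Delta(Y')\subseteq\Delta_n(Y')=\Delta_n(X).\]

Each $\Delta_n(X)$ is closed under continuous preimages. For suppose that $Y'$ extends $Y$ above $\alpha$, that $A\in\Delta(Y')$ by way of a filter $g$, and that $c$ is a continuous function. Use Theorem \ref{thm-neeman} at a Woodin cardinal below $\lambda$ to extend $Y'$ to $Y''$, above both $\alpha$ and the poset of $g$, so that $g$ and a code for $c$ lie in a generic extension of $P''$. By Lemma \ref{lem-pullback}(\ref{item-invariance}) and Remark \ref{rem-pullback}, $c^{-1}[A]\in\Delta(Y'')$.

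It follows that the sequence $\langle\Delta_n(X):n<\omega\rangle$ is eventually constant. Otherwise we could choose $n_0<n_1<\cdots$ and $A_k\in\Delta_{n_k}(X)\setminus\Delta_{n_{k+1}}(X)$. Then no $A_k$ would be a continuous preimage of a later $A_l$, contrary to Theorem \ref{thm-standard}(\ref{item-wqo}).

Fix $m$ and $\Delta$ with $\Delta_n(X)=\Delta$ for all $n\geq m$, and let $Y$ be $(X,m)$-admissible. Then $\Delta(Y)\subseteq\Delta_m(Y)=\Delta_m(X)=\Delta$, which is (1). For (2), choose $n\geq m$ with $\kappa_n>\alpha$, and use $A\in\Delta_n(X)$ together with $X\cap V_{\kappa_n+\omega}\subseteq Y$.
\end{proof}

\section{$\R$-genericity iterations with a prescribed derived model}\label{sec-iteration}

Fix a hull $X$, and let $m$ and $\Delta$ be given by Lemma \ref{lem-stable}. We say \emph{admissible} for $(X,m)$-admissible. An extension of an admissible hull above an ordinal $\alpha\geq\kappa_m+\omega$ is again admissible.

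We use the usual criterion for symmetric collapses \cite[Lemma 3.1.5]{Larson}. Let $W$ be a countable transitive model of $\ZFC$, let $\gamma$ be a limit of inaccessible cardinals of $W$, and let $\tau$ be a countable set of reals. Suppose that:
\begin{itemize}
\item each $x\in\tau$ lies in an extension of $W$ by a poset in $V_\gamma^W$;
\item $\R\cap W[x,y]\subseteq\tau$ for all $x,y\in\tau$;
\item $\gamma=\sup_{x\in\tau}\omega_1^{W[x]}$.
\end{itemize}
Then $\tau=\R^*_G$ for some $W$-generic $G\subseteq\Col(\omega,\less\gamma)$.

\begin{lem}\label{lem-represent}
Let $Y$ be admissible, and let $g$ be $P$-generic and below $\lambda$. In an extension of $V$ by $\Col(\omega,\mathcal{P}(\R))$ there are a transitive set $P_\omega$ that embeds elementarily into $V_{\theta_0}$, an elementary embedding $i\colon P[g]\to P_\omega[g]$, and a $P_\omega[g]$-generic filter $G\subseteq\Col(\omega,\less i(\bar\lambda))$ such that
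\[\R^*_G=\R^V,\qquad\Hom^*_G=\Delta,\qquad i(A)^*=A^\pi\ \text{ for all }A\in\uB_{\bar\lambda}^{P[g]}.\]
\end{lem}

\begin{proof}
In the extension, enumerate $\R^V$ as $\langle x_k:k<\omega\rangle$ and $\Delta$ as $\langle A_k:k<\omega\rangle$. We choose admissible hulls $Y_k\in V$ and increasing limit ordinals $\alpha_k\in Y_k\cap\lambda$ with $\alpha_k>\kappa_k$. Begin with $Y_0=Y$ and an $\alpha_0\geq\kappa_m+\omega$ such that $g$ is below $\alpha_0$. Given $Y_k$ and $\alpha_k$, apply Lemma \ref{lem-stable}(2) to $A_k$. Then apply Theorem \ref{thm-neeman}, above $\alpha_k$ and the poset just obtained. This gives $Y_{k+1}$ and $\alpha_{k+1}$ such that:
\begin{itemize}
\item $Y_{k+1}$ extends $Y_k$ above $\alpha_k$;
\item $A_k\in\Delta(Y_{k+1})$, by way of a filter below $\alpha_{k+1}$;
\item $(g,x_k)\in P_{k+1}[h_k]$ for some $P_{k+1}$-generic $h_k\in V$ below $\alpha_{k+1}$.
\end{itemize}
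Let $P_\omega$ be the transitive collapse of $\bigcup_kY_k$. Let $i_{k,l}\colon P_k\to P_l$ be the induced embeddings for $k\leq l\leq\omega$, and put $i=i_{0,\omega}$ and $\lambda_k=i_{0,k}(\bar\lambda)$. The union agrees with $Y_k$ on $V_{\alpha_k}$. So $i_{k,\omega}$ lifts to every generic extension of $P_k$ below $\alpha_k$, and the two extensions have the same reals.

We check the criterion above for $P_\omega[g]$, $\lambda_\omega$ and $\R^V$. The filters $h_k$ give the first two conditions, since the reals of $P_\omega[h_k]$ are those of $P_{k+1}[h_k]$ and so are in $V$. For the third, each $\xi<\lambda_\omega$ lies below the collapse of some $\alpha_k$, so it is coded by a real of $V$. Hence there is a $P_\omega[g]$-generic $G$ with $\R^*_G=\R^V$.

\begin{claim*}
Let $g'\in V$ be $P_k$-generic and below $\alpha_k$, and let $(T,T')$ witness that $A\in\uB_{\lambda_k}^{P_k[g']}$. Then $\p[i_{k,\omega}(T)]\cap\R^V=A^{\pi_k}$.
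\end{claim*}

\begin{proof}
Let $x\in\R^V$. Choose $l\geq k$ such that $x_l$ codes the pair $(g',x)$, so that $g',x\in P_{l+1}[h_l]$. By Lemma \ref{lem-pullback}(\ref{item-invariance}), $x$ is in $\p[i_{k,l+1}(T)]$ if $x\in A^{\pi_k}$, and in $\p[i_{k,l+1}(T')]$ otherwise. Apply $i_{l+1,\omega}$ pointwise to a branch. The claim follows because $i_{k,\omega}(T)$ and $i_{k,\omega}(T')$ have disjoint projections.
\end{proof}

The case $k=0$ and $g'=g$ gives $i(A)^*=A^\pi$. Any $g'$ as in the claim is coded by a real in $\R^*_G$, so it lies in some $P_\omega[g][G\restrict\xi]$. There the images of $T$ and $T'$ still witness membership in $\uB_{\lambda_\omega}$. So the claim shows that every $A_k$ is in $\Hom^*_G$.

Conversely, a member of $\Hom^*_G$ is given by a pair of trees in some $P_\omega[g']$, where $g'=g*(G\restrict\xi)$. The filter $g'$ is coded by a real in $\R^*_G$, so it is in $V$. For large $k$ it is $P_k$-generic and below $\alpha_k$, and the two trees are in the range of $i_{k,\omega}\colon P_k[g']\to P_\omega[g']$. By the claim, the given set is in $\Delta(Y_k)$, which is contained in $\Delta$ by Lemma \ref{lem-stable}(1).
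\end{proof}

The pointclass $\Delta$ in Lemma \ref{lem-represent} does not depend on $Y$ or $g$. This yields the last of the three lemmas used in Section \ref{sec-main}.

\begin{lem}\label{lem-witness}
The model $L(\Delta,\R)$ satisfies $\AD^++\AD_\R$, and its sets of reals are exactly the members of $\Delta$. Suppose that $Y$ is admissible, that $g$ is $P$-generic and below $\lambda$, and that $\vec A$ is a finite sequence from $\uB_{\bar\lambda}^{P[g]}$. Then:
\begin{enumerate}
\item the entries of $\vec A^\pi$ are in $\Delta$;
\item if $(\varphi,\vec A^\pi,B)\in\Delta^\#$ for some $B\in\Delta$, then there is a $\zeta<\bar\lambda$ such that, for every $P[g]$-generic $h\subseteq\Col(\omega,\zeta)$, some $C\in\uB_{\bar\lambda}^{P[g][h]}$ satisfies $(\varphi,\vec A^\pi,C^\pi)\in\Delta^\#$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $P_\omega$, $i$ and $G$ as in Lemma \ref{lem-represent}, noting that $X$ itself is admissible. The sharp of $\Hom^*_G$ computed in $P_\omega[g][G]$ is the true $\Delta^\#$. So the first assertion follows from Theorem \ref{thm-standard}(\ref{item-dm}), applied in $P_\omega[g]$. Part (1) is Lemma \ref{lem-stable}(1).

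For a formula $\psi$ and a finite sequence $\vec D$ from $\uB_\lambda$, let $\psi^*(\vec D)$ be the statement that $\Col(\omega,\less\lambda)$ forces $(\psi,\vec D^*)\in(\Hom^*)^\#$. In a generic extension of a collapsed hull, we interpret this with the preimage of $\lambda$. By homogeneity, the empty condition decides whether $(\psi,\vec D^*)\in(\Hom^*)^\#$. So Lemma \ref{lem-represent} and the elementarity of $i$ give
\begin{equation}\tag{$\dagger$}
P[g]\models\psi^*(\vec D)\iff(\psi,\vec D^\pi)\in\Delta^\#
\end{equation}
for every $P$-generic $g$ below $\lambda$ and every $\vec D$ from $\uB_{\bar\lambda}^{P[g]}$.

Now assume the hypothesis of (2). Since $B\in\Hom^*_G$, there is an infinite $\xi<i(\bar\lambda)$ such that $B=C^*$ for some $\uB_{i(\bar\lambda)}$ set $C$ of $P_\omega[g][G\restrict(\xi+1)]$. This model is a $\Col(\omega,\xi)$-generic extension of $P_\omega[g]$. The model $P_\omega[g][G]$ is a $\Col(\omega,\less i(\bar\lambda))$-generic extension of it with the same $\R^*$ and $\Hom^*$. By homogeneity and the elementarity of $i$, there is a $\zeta<\bar\lambda$ such that $\Col(\omega,\zeta)$ forces over $P[g]$ that $\varphi^*(\vec A',C)$ holds for some $C\in\uB_{\bar\lambda}$, where $\vec A'$ is the canonical expansion of $\vec A$.

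Let $h\subseteq\Col(\omega,\zeta)$ be $P[g]$-generic, and take such a $C$ in $P[g][h]$. By Lemma \ref{lem-pullback}(\ref{item-invariance}), $(\vec A')^\pi=\vec A^\pi$. Applying $(\dagger)$ to the filter $g*h$ gives $(\varphi,\vec A^\pi,C^\pi)\in\Delta^\#$.
\end{proof}

This completes the proof of the Main Theorem. Theorem \ref{thm-con} follows by forcing with $\Col(\omega,\lambda)$.

\begin{thebibliography}{99}

\bibitem{JSSS}
Ronald Jensen, Ernest Schimmerling, Ralf Schindler, and John Steel.
Stacking mice.
\emph{Journal of Symbolic Logic}, 74(1):315--335, 2009.

\bibitem{Larson}
Paul B. Larson.
\emph{The Stationary Tower: Notes on a Course by W. Hugh Woodin}, volume 32 of \emph{University Lecture Series}.
American Mathematical Society, 2004.

\bibitem{LSW}
Paul B. Larson, Grigor Sargsyan, and Trevor M. Wilson.
A model of the Axiom of Determinacy in which every set of reals is universally Baire.
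\emph{Forum of Mathematics, Sigma}, 13:e94, 2025.

\bibitem{LT}
Derek Levinson and Nam Trang.
Derived models in PFA.
arXiv:2501.05954, 2025.

\bibitem{LTW}
Derek Levinson, Nam Trang, and Trevor Wilson.
More derived models in PFA.
arXiv:2602.16854, 2026.

\bibitem{MartinSteel}
Donald A. Martin and John R. Steel.
Iteration trees.
\emph{Journal of the American Mathematical Society}, 7(1):1--73, 1994.

\bibitem{MS}
Sandra M\"uller and Grigor Sargsyan.
Towards a generic absoluteness theorem for Chang models.
\emph{Advances in Mathematics}, 2025.

\bibitem{Neeman}
Itay Neeman.
Determinacy in $L(\R)$.
In Matthew Foreman and Akihiro Kanamori, editors, \emph{Handbook of Set Theory}. Springer, 2010.

\bibitem{STiter}
Grigor Sargsyan and Nam Trang.
Sealing from iterability.
\emph{Transactions of the American Mathematical Society, Series B}, 8:229--248, 2021.

\bibitem{STexact}
Grigor Sargsyan and Nam Trang.
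The exact consistency strength of the generic absoluteness for the universally Baire sets.
\emph{Forum of Mathematics, Sigma}, 12, 2024.

\bibitem{LSA}
Grigor Sargsyan and Nam Trang.
\emph{The Largest Suslin Axiom}, volume 56 of \emph{Lecture Notes in Logic}.
Cambridge University Press, 2024.

\bibitem{Solovay}
Robert M. Solovay.
The independence of DC from AD.
In \emph{Cabal Seminar 76--77}, volume 689 of \emph{Lecture Notes in Mathematics}, pages 171--183. Springer, 1978.

\bibitem{SteelFree}
John R. Steel.
A stationary-tower-free proof of the derived model theorem.
In \emph{Advances in Logic}, volume 425 of \emph{Contemporary Mathematics}, pages 1--8. American Mathematical Society, 2007.

\bibitem{SteelDMT}
John R. Steel.
The derived model theorem.
In \emph{Logic Colloquium 2006}, volume 32 of \emph{Lecture Notes in Logic}, pages 280--327. Cambridge University Press, 2009.

\bibitem{Viale}
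Matteo Viale.
Guessing models and generalized Laver diamond.
\emph{Annals of Pure and Applied Logic}, 163(11):1660--1678, 2012.

\bibitem{VW}
Matteo Viale and Christoph Wei\ss.
On the consistency strength of the proper forcing axiom.
\emph{Advances in Mathematics}, 228(5):2672--2687, 2011.

\end{thebibliography}

\end{document}
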